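\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{{\sf Tr}}
\newcommand{\conv}{{\sf conv}}
\newcommand{\dist}{{\sf dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\argmin}{\mathop{\rm arg\,min}}

\title{The Computational Limit of Minimax Estimation over Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimax rate for estimating a Gaussian mean in a convex set $K\subset\RR^p$ is known for every $K$. It has been open whether this rate can be attained efficiently whenever one can optimize efficiently over $K$. We show that it cannot. Let $\sigma$ be the noise level. Over convex sets of minimax risk at most $\epsilon^2\in[2\sigma^2,p\sigma^2]$, the best risk of a procedure that solves $Q$ convex programs over $K$ is, up to universal constants,
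\[
\epsilon^2+\min\left\{\sigma\epsilon\sqrt p,\ \epsilon^2p/\log(eQ)\right\}.
\]
Thus least squares, which can lose a factor $\sqrt p$, is unimprovable in the worst case even with $e^{\sqrt p}$ programs. Near any given symmetric body, we characterize the risk attainable with polynomially many programs, up to logarithms, by one geometric quantity. Finally, under the planted clique hypothesis, polynomial-time estimators must lose a factor $p^{1/4-o(1)}$ on polytopes given by $4p+1$ inequalities, and the maximal factor $p^{1/2-o(1)}$ on sets given by a small semidefinite program.
\end{abstract}

\section{Introduction}

Prior information in high-dimensional statistics often comes as a convex constraint. Convexity is attractive for two reasons: the minimax theory is well understood, and optimization over the constraint is usually tractable. This paper asks whether the two benefits can be had together. We work with the model
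\begin{equation}\label{model}
Y=\theta+\sigma Z,\qquad Z\sim N(0,I_p),\qquad\theta\in K,
\end{equation}
where $K\subset\RR^p$ is compact and convex. Writing $|\cdot|$ for the Euclidean norm, the minimax risk is
\[
R^*(K)=\inf_{\hat\theta}\sup_{\theta\in K}\E|\hat\theta-\theta|^2 .
\]
Many familiar problems have this form.

\medskip\noindent
{\bf Smoothness Classes.} For ellipsoids and hyperrectangles, linear shrinkage attains the minimax rate \cite{DLM}.

\medskip\noindent
{\bf Linear Inequality Constraints.} Monotonicity, convexity and Lipschitz conditions on a bounded regression function make $K$ a polytope with an explicit list of inequalities.

\medskip\noindent
{\bf Linear Inverse Problems.} If a coefficient vector lies in an atomic norm ball, then prediction under a fixed design is model \eqref{model}, with $K$ the image of that ball.

\medskip
Two questions arise for a general $K$.
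\begin{itemize}
\item[]{\bf Statistical Question:} Which feature of $K$ determines $R^*(K)$?
\item[]{\bf Computational Question:} Suppose convex programs over $K$ can be solved efficiently. Can $R^*(K)$ then be attained efficiently? If not, what is the best attainable risk?
\end{itemize}
The first question has been answered. We answer the second.

\subsection{Estimation under Convex Constraints}

Building on the entropy methods of Le Cam, Birg\'e, and Yang and Barron \cite{YB}, Neykov \cite{N23} showed that local metric entropy determines $R^*(K)$ up to constants. His estimator searches through packing sets and is not efficient. Least squares is efficient, but its risk is governed by local Gaussian width, and Chatterjee \cite{Ch} showed that it can miss the minimax rate by a power of $p$. Prasadan and Neykov \cite{PN} study this loss in detail.

A failure of least squares is not a computational barrier, since another simple estimator may succeed. Indeed, efficient near-minimax estimators are known for increasingly wide classes. These include intersections of centered ellipsoids and slabs \cite{JN}, certain type-2 bodies \cite{N25}, and symmetric norm balls given by a gauge oracle \cite{N26}. To our knowledge, no obstruction to extending this line of work to all tractable convex sets was known.

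The established statistical--computational gaps concern non-convex parameter spaces such as sparse low-rank matrices \cite{BR,MW,BBH}. The convex hulls of those spaces are themselves intractable, which is why Chandrasekaran and Jordan \cite{CJ} trade statistical accuracy for tractable relaxations. In our setting nothing has to be relaxed.

\subsection{Geometric Characterization of the Attainable Risk}

Our starting point is the geometric framework of Cai, Liang and Rakhlin \cite{CLR}. They control the residual in the dual of an atomic norm and bound the noise in that norm by a Gaussian width. The duality inequality then turns this into a bound on the error. Their lower bounds come from rescaling a packing of the tangent cone, and so involve entropy instead of width. For inference, they correct the estimate with a matrix that acts as an approximate inverse in the dual norm.

We combine these ideas by inserting an approximate identity into the dual-norm program and optimizing over it. The key observation is that this optimization is convex dual to the choice of a Gaussian prior with two properties. Its posterior mean lies in $K$, and its posterior fluctuation in each fixed direction is smaller than the extent of $K$ in that direction. A point drawn from such a prior may lie far outside $K$. Yet if we add it to $K$, no short sequence of convex programs notices, even when guided by the data. So the quantity that bounds the risk of one dual-norm program from above bounds the risk of every oracle-efficient procedure from below.

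Hiding a spike in a Euclidean ball is a standard device in oracle lower bounds for the diameter and for quadratic maximization \cite{BGK,BLN}. Our problem differs in that the algorithm sees a noisy copy of the spike, and the body is arbitrary.

\subsection{Our Contributions}

\begin{itemize}
\item {\bf A sharp trade-off between computation and risk.} For every budget of convex programs, we determine the worst-case risk up to universal constants (Theorem \ref{trade}). No complexity assumption is needed.
\item {\bf A local geometric theory.} For every symmetric body $K$, a quantity $\rho(K)$ determines, up to logarithms, the risk attainable with polynomially many programs on $K$ and its one-spike perturbations (Theorems \ref{upper} and \ref{lower}).
\item {\bf Hardness for explicit constraints.} Under the planted clique hypothesis, polynomial gaps persist when $K$ is given by linear or semidefinite inequalities (Theorem \ref{explicit}). In the semidefinite case the exponent is optimal.
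\end{itemize}

\subsection{Organization of the Paper}

Section \ref{prelim} introduces the oracle model, the geometric quantities and the estimators. Section \ref{oracle} gives the bounds in the oracle model, with examples. Section \ref{white} treats explicit constraints, and Section \ref{disc} discusses what remains open. The theorems are proved in Section \ref{proofs}. Technical lemmas and corollaries are proved in the appendices.

\section{Preliminaries and Algorithms}\label{prelim}

We write $B(x,r)$ for the closed Euclidean ball, $B_2^p=B(0,1)$, and $g$ for a standard Gaussian vector. For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ are the spectral and Frobenius norms. The letters $c,C,C_0,\dots$ denote positive universal constants, and $\asymp$ is equality up to such constants. After rescaling $K$, \emph{we take $\sigma=1$ except in Section \ref{white} and the proof of Theorem \ref{explicit}}.

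\subsection{Convex Geometry and the Oracle Model}

A \emph{symmetric body} is a compact convex set $K=-K$ with non-empty interior. It is the unit ball of a norm $\|\cdot\|_K$. The dual norm is $h_K(u)=\max_{x\in K}\ip ux$, and $K^\circ=\{u:h_K(u)\le1\}$. For $v\in\RR^p$ put
\[
K_v=\conv(K\cup\{v,-v\}),\qquad\text{so that}\qquad h_{K_v}(u)=\max\{h_K(u),|\ip uv|\}.
\]

\begin{definition}[Oracle Estimator]
An oracle for a compact convex set receives a convex function $f:\RR^p\to\RR$ and returns a minimizer of $f$ over the set. A \emph{$Q$-call estimator} observes $Y$, makes at most $Q$ adaptively chosen calls, and outputs a point of $\RR^p$. It may use randomness and unlimited computation. Its risk is taken in the worst case over the oracle's rule for breaking ties.
\end{definition}

All rules are assumed measurable. One call performs exact projection, linear optimization, membership or separation. Our lower bounds also allow calls that return the gauge and one of its subgradients. They therefore cover every polynomial-time algorithm in the usual oracle models of convex optimization \cite{GLS}.

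\subsection{Gaussian Width, Entropy, and the Hidden Risk}

The Gaussian width of a bounded set $T$ is $w(T)=\E\sup_{x\in T}\ip gx$. A small minimax risk restricts both the local entropy and the local width.

\begin{lemma}[Entropy and Width]\label{entropy}
Let $K$ be compact and convex, with $R^*(K)\le\epsilon^2$ and $\epsilon\ge1$. Put $r_0=8\epsilon$ and $H=258\epsilon^2$, and let $x\in K$.
\begin{enumerate}
\item[(a)] For $r\ge\delta\ge r_0$, the set $K\cap B(x,r)$ is covered by at most $\exp(H\lceil\log_2(r/\delta)\rceil)$ balls of radius $\delta$ centered in $K$.
\item[(b)] For all $r>0$, $w(K\cap B(x,r))\le C\epsilon(r+\sqrt p)$.
\end{enumerate}
\end{lemma}

The attainable risk is described by a third quantity.

\begin{definition}[Hidden Risk]
For a symmetric body $K$ and $L\ge1$, let
\begin{equation}\label{rho}
\rho_L(K)=\max\Big\{\Tr\,\Sigma(I+\Sigma)^{-1}:\ \Sigma\succeq0,\ \max_{u\in K^\circ}u^\top\Sigma u\le\frac1L,\ \E\|\Sigma g\|_K^2\le1\Big\}.
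\end{equation}
The \emph{hidden risk} of $K$ is $\rho(K)=\rho_1(K)$.
\end{definition}

The objective is the Bayes risk of the prior $N(0,\Sigma)$. For $L=1$, the first constraint says that $\Sigma^{1/2}B_2^p\subset K$. The second controls the norm of the posterior mean. The feasible set is compact and convex. The objective is concave and vanishes at $0$, so $\rho_L(K)\ge\rho(K)/L$.

\subsection{Point Estimation via Convex Programs}

We use two programs. The first is least squares, the Euclidean projection $\Pi_K(Y)$. The second is built from a dual solution of \eqref{rho}.

\begin{lemma}[Approximate Identity]\label{dual}
Let $K$ be a symmetric body, $\rho=\rho(K)$, and $\lambda=C_0\rho\log(ep)$ for a sufficiently large $C_0\ge1$. There are $p\times p$ matrices $P,\Omega$ and a set $\mathcal U\subset K^\circ$ of at most $p^2+p+2$ vectors with the following properties. Writing $q(x)=\max_{u\in\mathcal U}|\ip ux|$, for all $x\in\RR^p$,
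\begin{gather}
\|P\|_F^2\le4\rho,\qquad \E\,h_K(\Omega g)^2\le\lambda^2,\qquad|\Omega^\top x|\le\lambda\,q(x),\label{cert1}\\
|x|^2\le\ip{(P+\Omega)x}{x}+\rho\,q(x)^2.\label{cert2}
\end{gather}
\end{lemma}

Since $q\le1$ on $K$, the matrix $P+\Omega$ can replace the identity there at a cost of $\rho$. By \eqref{cert1}, it transmits little noise. We define
\begin{equation}\label{program}
\hat\theta\in\argmin_{x\in K}\|Y-x\|_\sharp,\qquad\text{where}\qquad\|z\|_\sharp=\sqrt\lambda\,|Pz|+h_K(\Omega z).
\end{equation}
The matrices depend on $K$ but not on the data.

\section{Local Geometric Theory: Oracle Setting}\label{oracle}

An estimator designed for one known set needs no oracle, so a local benchmark has to involve a family of sets. We use the sets obtained from $K$ by adding a single pair of points. Define
\[
R_Q(K)=\inf_{Q\text{-call }\hat\theta}\ \sup_{|v|\le\sqrt p}\ \sup_{\theta\in K_v}\E|\hat\theta-\theta|^2 .
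\]
Here the estimator knows $K$ and has an oracle for $K_v$. Without a limit on $Q$, the added points cost almost nothing.

\begin{lemma}[Stability of the Minimax Risk]\label{stable}
For a symmetric body $K$ and $|v|\le\sqrt p$, we have $R^*(K_v)\le C(R^*(K)+\log(ep))$.
\end{lemma}

\subsection{Local Geometric Upper Bound}

\begin{theorem}[Upper Bound]\label{upper}
Let $K$ be a symmetric body.
\begin{enumerate}
\item[(a)] The estimator \eqref{program} satisfies $\sup_{\theta\in K}\E|\hat\theta-\theta|^2\le C\rho(K)\log(ep)$.
\item[(b)] If $Q\ge6p^2$, then $R_Q(K)\le C(\rho(K)+1)\log(ep)$.
\end{enumerate}
\end{theorem}

In part (b) we probe the oracle in the directions of $\mathcal U$. Either a probe exposes $v$, or the certificate of Lemma \ref{dual} remains valid for $K_v$.

\subsection{Local Geometric Lower Bound}

\begin{theorem}[Lower Bound]\label{lower}
Let $K$ be a symmetric body, $Q\ge1$, and $L=\log(eQ)$. Then
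\[
R_Q(K)\ge c\,\rho_L(K)\ge c\,\rho(K)/\log(eQ).
\]
\end{theorem}

Hence, for every polynomial budget $Q\ge6p^2$, the quantities $R_Q(K)+1$ and $\rho(K)+1$ agree within a factor $O(\log p)$.

\subsection{The Trade-off between Computation and Risk}

We now allow all compact convex sets, symmetric or not. Let
\[
\mathcal E(p,\epsilon,Q)=\inf_{Q\text{-call }\hat\theta}\ \sup_{K:\,R^*(K)\le\epsilon^2}\ \sup_{\theta\in K}\E|\hat\theta-\theta|^2 .
\]

\begin{theorem}[Sharp Trade-off]\label{trade}
For $2\le\epsilon^2\le p$ and every $Q\ge1$,
\[
\mathcal E(p,\epsilon,Q)\asymp\epsilon^2+\min\Big\{\epsilon\sqrt p,\ \frac{\epsilon^2p}{\log(eQ)}\Big\}.
\]
Least squares attains this rate, with one call, whenever $\log Q\le\epsilon\sqrt p$.
\end{theorem}

Upper bounds of this type for least squares appear in \cite{PN}; we include a short proof. The new statements are the lower bound and the upper bound for large $Q$.

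\begin{corollary}\label{ratio}
Least squares has risk at most $C\sqrt p\,R^*(K)$ on every compact convex $K$. If a $Q$-call estimator has risk at most $\alpha R^*(K)$ on every compact convex $K\subset\RR^p$, $p\ge2$, then
\[
\alpha\ge c\min\{\sqrt p,\ p/\log(eQ)\}.
\]
In particular, attaining the minimax rate up to a constant takes exponentially many calls in $p$.
\end{corollary}

\begin{remark}
The hard sets are $(aB_2^p)_v$. They lie between $B_2^p$ and $\sqrt pB_2^p$ and are within a factor $\sqrt2$ of an ellipsoid. So their type-2 constant is at most $\sqrt2$. A bounded type-2 constant alone therefore does not suffice, and results such as \cite{N25,N26} need some further structure.
\end{remark}

\subsection{Examples}

\begin{corollary}\label{symm}
Let $K$ be a symmetric body. Suppose the only symmetric matrices commuting with all its orthogonal symmetries are the multiples of $I$. Let $r$ be its inradius and $\ell=(\E\|g\|_K^2)^{1/2}$. Then $\rho(K)\asymp p\min\{1,r^2,1/\ell\}$.
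\end{corollary}

\noindent{\bf Euclidean ball} of radius $a\in[1,\sqrt p]$. Here $\rho\asymp a\sqrt p$, while $R^*\le a^2$.

\smallskip\noindent{\bf Cross-polytope} of $\ell_1$ radius $a\in[1,p]$. Here $\rho\asymp a$. The set contains a cube $[-1,1]^{\lfloor a\rfloor}$, so $R^*\ge ca$ and there is no polynomial gap.

\smallskip\noindent{\bf Hypercube} $[-a,a]^p$ with $a\le1$. Here $\rho\le pa^2\asymp R^*$, and again there is no polynomial gap.

\smallskip\noindent{\bf Convex hull of the $d\times d$ orthogonal matrices.} Here $p=d^2$, $r=1$ and $\ell\asymp\sqrt d$. Thus $\rho\asymp d^{3/2}$, while $R^*\le d$.

\smallskip
The gaps in the first and last examples concern the family $\{K_v\}$, not the single known body $K$.

\section{Computational Limits: Explicit Setting}\label{white}

An oracle bound leaves open whether an algorithm can gain by reading the constraints. For symmetric polytopes it can: a linear estimator computed from the inequalities is minimax up to logarithmic factors \cite{JN}. We show that this fails for general polytopes, under the following standard assumption \cite{BR,MW,BBH}.

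\begin{definition}[Planted Clique Hypothesis]
Fix any $\beta\in(0,1/2)$. No randomized polynomial-time test distinguishes $G(n,1/2)$ from $G(n,1/2)$ with a clique planted on $\lfloor n^\beta\rfloor$ random vertices, with both error probabilities tending to zero.
\end{definition}

The estimator now receives $\sigma$, $Y$ and a description of $K$, and may output any point of $\RR^p$. Real numbers are truncated to polynomially many bits, as in \cite{MW}.

\begin{theorem}[Explicit Constraints]\label{explicit}
Assume the planted clique hypothesis, and let $\eta>0$. There is no randomized polynomial-time estimator with either of the following guarantees for all large $p$ and all $\sigma$.
\begin{enumerate}
\item[(a)] Its risk is at most $p^{1/4-\eta}R^*(K)$ on every polytope $K\subset[0,1]^p$ given by $4p+1$ linear inequalities with integer coefficients in $[-p,p]$.
\item[(b)] Its risk is at most $p^{1/2-\eta}R^*(K)$ on every compact set given by such inequalities together with one linear matrix inequality of order $p+1$, in which auxiliary variables are allowed.
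\end{enumerate}
\end{theorem}

By Corollary \ref{ratio}, the exponent in (b) is the largest that least squares can lose.

The sets are built from a graph on $p$ vertices and an integer $k$. Let $A_{ij}=1$ on edges, $A_{ij}=-1$ on non-edges, and $A_{ii}=0$. With $b=\lceil3\sqrt{k\log p}\rceil+1$, define
\begin{align*}
K_{\rm LP}(A)&=\Big\{x\in[0,1]^p:\ \sum_ix_i\le k,\ \|Ax-kx\|_\infty\le b\Big\},\\
K_{\rm SDP}(A)&=\Big\{x\in K_{\rm LP}(A):\ \exists X,\ \begin{pmatrix}1&x^\top\\x&X\end{pmatrix}\succeq0,\ X_{ii}=x_i,\ X_{ij}=0\text{ if }A_{ij}=-1\Big\}.
\end{align*}
The first set pairs an $\ell_1$ bound with a dual-norm bound on the residual of an eigenvalue equation, in the manner of \cite{CLR}. The second intersects it with Lov\'asz's theta body \cite{GLS}. Both are compact and contain $0$. A planted clique turns them into thin spikes.

\begin{lemma}[Explicit Spikes]\label{spike}
Let $A$ come from $G(p,1/2)$ with a clique planted on a set $S$ of size $k$. With probability $1-o(1)$, we have $1_S\in K_{\rm SDP}(A)$ and
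\[
\max_{x\in K_{\rm LP}(A)}\dist(x,\RR1_S)^2\le C\sqrt{k\log p},\qquad
\max_{x\in K_{\rm SDP}(A)}\dist(x,\RR1_S)^2\le C\log^4p .
\]
\end{lemma}

\section{Discussion}\label{disc}

The gap can be read in terms of sample size. Take $n$ observations, so that $\sigma=n^{-1/2}$, and consider the sets $(aB_2^p)_v$. Risk of order $a^2$ is possible once $n\ge a^{-2}$. By Theorem \ref{lower}, a procedure with polynomially many calls needs $n$ of order $p/a^2$. At that sample size the raw average succeeds without using the constraint.

Three limitations remain. First, apart from least squares, our upper bounds count oracle calls rather than running time. In particular, we do not claim that the matrices of Lemma \ref{dual} can always be computed efficiently. Second, Theorems \ref{upper} and \ref{lower} differ by logarithmic factors. Third, for explicit polytopes we locate the exponent of the gap only between $1/4$ and $1/2$.

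\section{Proofs}\label{proofs}

We prove Lemma \ref{dual} first and then the four theorems. We will need a standard fact about least squares on a net. Its proof, and those of Lemmas \ref{entropy}, \ref{stable} and \ref{spike}, are in Appendix \ref{applem}.

\begin{lemma}[Selection]\label{select}
Let $F\subset\RR^p$ be finite and $\delta\ge1$. Suppose that $\dist(\theta,F)\le\delta$, and that $B(\theta,s\delta)$ contains at most $\exp(s\delta^2)$ points of $F$ for each $s\ge1$. If $Y'\sim N(\theta,\tau^2I)$ with $\tau^2\le2$, then a point $\hat f\in F$ nearest to $Y'$ satisfies $\E|\hat f-\theta|^2\le C\delta^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{dual}]
In the space of symmetric matrices, set
\[
\mathcal F_1=\{\Sigma\succeq0:\ u^\top\Sigma u\le1\ \text{for all }u\in K^\circ\},\qquad
\mathcal F_2=\{\Sigma:\ \E\|\Sigma g\|_K^2\le1\}.
\]
Let $\Sigma_*$ attain $\rho$, and let $s_i$ be its eigenvalues. The gradient of the objective at $\Sigma_*$ is $\Gamma=(I+\Sigma_*)^{-2}$. First-order optimality gives
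\[
\Tr\,\Gamma\Sigma\le\Tr\,\Gamma\Sigma_*\le\rho\qquad\text{for all }\Sigma\in\mathcal F_1\cap\mathcal F_2 .
\]
Put $P=I-\Gamma$. Its eigenvalues lie in $[0,2s_i/(1+s_i)]$, so $\|P\|_F^2\le4\rho$.

The origin belongs to $\mathcal F_1$ and to the interior of $\mathcal F_2$. Hence the support function of $\mathcal F_1\cap\mathcal F_2$ is the infimal convolution of the two support functions, and the infimum is attained. Both support functions are non-negative. Therefore
\[
\Gamma=\Gamma_1+\Gamma_2,\qquad\sup_{\Sigma\in\mathcal F_j}\Tr\,\Gamma_j\Sigma\le\rho\quad(j=1,2).
\]

\emph{The first piece.} Let $\mathcal C=\conv\{uu^\top:u\in K^\circ\}$, a compact set containing $0$. The set $\mathcal C-\{D:D\succeq0\}$ is closed and convex, and its polar is $\mathcal F_1$. By the bipolar theorem, $\Gamma_1\preceq\rho U_1$ for some $U_1\in\mathcal C$.

\emph{The second piece.} Consider Gaussian $L_2$ space with values in $(\RR^p,\|\cdot\|_K)$. The maps $g\mapsto\Sigma g$ with $\Sigma$ symmetric form a subspace, on which the functional $\Tr\,\Gamma_2\Sigma$ has norm at most $\rho$. By Hahn--Banach there is a map $\varphi:\RR^p\to\RR^p$ with
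\[
\E\,h_K(\varphi(g))^2\le\rho^2,\qquad\E\ip{\varphi(g)}{\Sigma g}=\Tr\,\Gamma_2\Sigma\quad\text{for all symmetric }\Sigma .
\]
Put $\Omega=\E\,\varphi(g)g^\top$. Then $(\Omega+\Omega^\top)/2=\Gamma_2$, and $g\mapsto\Omega g$ is the projection of $\varphi$ onto linear functions. Pisier's $K$-convexity inequality \cite[Chapter 2]{Pi} states that this projection has norm at most $C\log(ep)$ on Gaussian $L_2$ space with values in any $p$-dimensional normed space. Thus $\E\,h_K(\Omega g)^2\le\lambda^2$.

\emph{The probes.} Since $\Omega g\in h_K(\Omega g)K^\circ$, the last bound shows that $\Omega\Omega^\top=\E(\Omega g)(\Omega g)^\top$ equals $\lambda^2U_2$ for some $U_2\in\mathcal C$. By Carath\'eodory's theorem, each $U_j$ is a convex combination of at most $p(p+1)/2+1$ matrices $uu^\top$ with $u\in K^\circ$. Let $\mathcal U$ collect these vectors, so that $x^\top U_jx\le q(x)^2$. The case $j=2$ completes \eqref{cert1}. The case $j=1$, together with $I=P+\Gamma_2+\Gamma_1$, gives \eqref{cert2}.
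\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
To \emph{probe} a direction $u$, maximize $\ip ux$ over $K_v$. The probe \emph{passes} if the value is $h_K(u)$, that is, if $|\ip uv|\le h_K(u)$. Otherwise the unique maximizer is $v$ or $-v$, and $K_v$ becomes known.

The estimator has three steps.
\begin{enumerate}
\item Probe every $u\in\mathcal U$.
\item Find a minimizer $\hat\theta$ of $\|Y-x\|_\sharp$ over $K_v$. The seminorm is built from $K$, so this is one call.
\item Probe $\Omega(Y-\hat\theta)$.
\end{enumerate}
If all probes pass, output $\hat\theta$. Otherwise output the estimator for $K_v$ provided by Lemma \ref{stable}. The number of calls is at most $p^2+p+4\le6p^2$.

Suppose all probes pass. Let $\Delta=\hat\theta-\theta$ and $\xi=\|Z\|_\sharp$. Because $\theta$ is feasible, $\|Y-\hat\theta\|_\sharp\le\xi$. From $\Delta=Z-(Y-\hat\theta)$ and the probe in Step 3,
\[
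\sqrt\lambda\,|P\Delta|\le2\xi,\qquad
h_{K_v}(\Omega\Delta)\le h_{K_v}(\Omega Z)+h_K(\Omega(Y-\hat\theta))\le2\xi+|\ip{\Omega Z}{v}|.
\]
Step 1 gives $q\le1$ on $K_v$. Since $\Delta\in2K_v$, we have $q(\Delta)\le2$ and $\ip{\Omega\Delta}{\Delta}\le2h_{K_v}(\Omega\Delta)$. Now \eqref{cert2} yields
\[
|\Delta|^2\le\frac{2\xi}{\sqrt\lambda}|\Delta|+4\xi+2|\ip{\Omega Z}{v}|+4\rho,
\]
and hence
\begin{equation}\label{self}
|\Delta|^2\le\frac{4\xi^2}{\lambda}+8\xi+4|\ip{\Omega Z}{v}|+8\rho .
\end{equation}
By \eqref{cert1}, $(\E\xi^2)^{1/2}\le2\sqrt{\lambda\rho}+\lambda\le3\lambda$. The outcome of Step 1 does not depend on the data, and when it passes, $\E|\ip{\Omega Z}{v}|\le|\Omega^\top v|\le\lambda$. So the right side of \eqref{self} has expectation at most $72\lambda$.

For $v=0$ all probes pass, which proves (a). In particular $R^*(K)\le72\lambda$. For general $v$, the event that some probe fails contributes at most the full risk of the fallback estimator. By Lemma \ref{stable} this is at most $C(\lambda+\log(ep))$, which proves (b).
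\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We use twice that $\E\|G\|_K^2$, for a centered Gaussian vector $G$, is monotone in the covariance of $G$. This follows from Jensen's inequality.

Let $\Sigma_*$ attain $\rho_L(K)$ and put $\Sigma=\Sigma_*(I+\Sigma_*)^{-1}$. Since $\Sigma\preceq\Sigma_*$ and $\Sigma^2\preceq\Sigma_*^2$, the matrix $\Sigma$ is feasible in \eqref{rho}. Also $\Sigma\preceq I$ and $\Tr\,\Sigma=\rho_L(K)$.

\emph{The prior.} Let $\kappa=1/200$. Draw $v\sim N(0,\kappa\Sigma)$ and take $\theta=v\in K_v$. With $S=\kappa\Sigma(I+\kappa\Sigma)^{-1}$,
\[
v=SY+W,\qquad W\sim N(0,S)\ \text{ independent of }Y .
\]
The covariance of $SY$ is $\kappa^2\Sigma^2(I+\kappa\Sigma)^{-1}\preceq\kappa^2\Sigma^2$. By Markov's inequality,
\begin{equation}\label{bad}
\PP(\|SY\|_K>1/2)\le2\kappa,\qquad\PP(|v|>\sqrt p)\le\kappa .
\end{equation}

\emph{The reference run.} Run the estimator on $Y$ with a fixed oracle for $K$, and call the output $\hat\theta_0$. This whole run is independent of $W$.

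If a call $f$ returns $x$, optimality provides $u\in-\partial f(x)$ with $\ip ux=h_K(u)$. Suppose that
\begin{equation}\label{hidden}
|\ip uv|\le h_K(u).
\end{equation}
Then $f(x')\ge f(x)-\ip u{x'-x}\ge f(x)$ for all $x'\in K_v$, so $x$ is also a correct answer for $K_v$. A gauge call at $x$ returns $\|x\|_K$ and a vector $u\in K^\circ$ with $\ip ux=\|x\|_K$. Under \eqref{hidden}, $\|x\|_K=\ip ux\le\|x\|_{K_v}\le\|x\|_K$, so this answer is also correct for $K_v$.

The run thus determines at most $Q$ vectors $u$, independent of $W$. Each satisfies $u^\top Su\le\kappa h_K(u)^2/L$. The probability that $|\ip uW|>h_K(u)/2$ for one of them is therefore at most $2Qe^{-L/(8\kappa)}\le2e^{-24}$. Combine this with \eqref{bad}. With probability at least $23/24$, we have $|v|\le\sqrt p$ and \eqref{hidden} holds for every call.

Let the oracle for $K_v$ repeat the reference answer whenever that answer is correct. On the event above, the actual output is then $\hat\theta_0$.

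\emph{The error.} The vector $SY-\hat\theta_0$ is independent of $W$. Anderson's inequality, followed by the Paley--Zygmund inequality with $\E|W|^4\le3(\Tr\,S)^2$, gives
\[
\PP\big(|v-\hat\theta_0|^2\ge\tfrac12\Tr\,S\big)\ge\PP\big(|W|^2\ge\tfrac12\Tr\,S\big)\ge\tfrac1{12}.
\]
So with probability at least $1/24$, the vector $v$ is admissible and the loss is at least $\frac12\Tr\,S\ge\kappa\rho_L(K)/4$. The maximal risk is at least $\kappa\rho_L(K)/96$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trade}]
Put $L=\log(eQ)$.

\emph{Lower bound.} Take $K=aB_2^p$ with $a^2=\epsilon^2-1\ge\epsilon^2/2$. Every point of $K_v$ is within $a$ of $\RR v$. Projecting $Y$ onto $\RR v$ shows that $R^*(K_v)\le a^2+1=\epsilon^2$.

The matrix $sI$ with $s=\min\{a^2/L,\,a/\sqrt p\}\le1$ is feasible in \eqref{rho}. So $\rho_L(K)\ge ps/2$, and Theorem \ref{lower} gives the second term of the rate. For the first term, $K$ contains a cube of half-side $a/\sqrt p\le1$. A two-point bound in each coordinate gives $R^*(K)\ge ca^2$.

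\emph{Least squares.} Let $R^*(K)\le\epsilon^2$ and $\Delta=\Pi_K(Y)-\theta$, so that $|\Delta|^2\le\ip Z\Delta$. For $r>0$ put $\xi=\sup\{\ip Z{x-\theta}:x\in K\cap B(\theta,r)\}$. If $|\Delta|\ge r$, convexity gives $\ip Z\Delta\le\xi|\Delta|/r$. Hence $|\Delta|\le\max\{r,\xi/r\}$. The Gaussian Poincar\'e inequality gives $\E\xi^2\le(\E\xi)^2+r^2$. With $r^2=\epsilon\sqrt p$, Lemma \ref{entropy}(b) yields
\begin{equation}\label{lse}
\E|\Pi_K(Y)-\theta|^2\le C(\epsilon^2+\epsilon\sqrt p).
\end{equation}
This holds for every $\epsilon\ge1$. It proves the upper bound when $L\le C_1\epsilon\sqrt p$, for any fixed $C_1$.

\emph{Large budgets.} Let $L>C_1\epsilon\sqrt p$ with $C_1$ large. With an independent $Z'\sim N(0,I)$, form $Y_1=Y+Z'$ and $Y_2=Y-Z'$. These are independent $N(\theta,2I)$ vectors. Put $x_0=\Pi_K(Y_1)$, $r=8\sqrt p$, and $D=K\cap B(x_0,r)$.

Draw independent standard Gaussian vectors $g_1,\dots,g_{Q-1}$, and let $x_i$ maximize $\ip{g_i}x$ over $D$. Each $x_i$ costs one call, with objective
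\[
-\ip{g_i}x+(|g_i|+1)\max\{|x-x_0|-r,\,0\}.
\]
The penalty is exact, because a point of $K\setminus D$ is improved by moving toward $x_0$. For a radius $\delta$ fixed below, let $F$ be a maximal subset of $\conv\{x_1,\dots,x_{Q-1}\}$ with pairwise distances greater than $\delta$. Output the point of $F$ nearest to $Y_2$.

If $|Y_1-\theta|>r$, the loss is at most $4|Y_1-\theta|^2$. This event contributes at most $C$ to the risk. Now condition on $Y_1$ with $|Y_1-\theta|\le r$, so that $\theta\in D$.

By Lemma \ref{entropy}(a), there is a set $\mathcal N\subset D':=K\cap B(x_0,2r)$ that covers $D$ at radius $r_0$ and satisfies $\log|\mathcal N|\le C\epsilon\sqrt p\le L/4$. Let $z_i\in\mathcal N$ be within $r_0$ of $x_i$. Let $T_i$ be the event that $\dist(\theta,\conv\{z_1,\dots,z_i\})>\delta$. We show that on $T_i$ the next call has a fair chance of finding a new point of $\mathcal N$.

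On $T_i$ there is a unit vector $u$, determined by the past, with $\ip u{\theta-z_j}\ge\delta$ for all $j\le i$. Write $g_{i+1}=su+g'$ with $g'\perp u$, and set
\[
\zeta=\sup_{z\in D'}\ip{g'}{z-\theta}+r_0|g'|\ \ge0 .
\]
Given the past, $s$ and $\zeta$ are independent. Jensen's inequality and Lemma \ref{entropy}(b) give $\E\zeta\le C_2\epsilon\sqrt p$. If $s\ge0$ and $z_{i+1}\in\{z_1,\dots,z_i\}$, then
\[
0\le\ip{g_{i+1}}{x_{i+1}-\theta}\le\ip{g_{i+1}}{z_{i+1}-\theta}+r_0|g_{i+1}|\le-s(\delta-r_0)+\zeta .
\]
Choose
\[
\delta=3r_0+6C_2\,\epsilon\sqrt{p/L}.
\]
Then a repetition is impossible when $s\ge\sqrt L/2$ and $\zeta\le2C_2\epsilon\sqrt p$. This event has conditional probability at least $ce^{-L/4}$.

The events $T_i$ decrease, and at most $|\mathcal N|$ new points can ever be found. Counting them in expectation gives
\[
ce^{-L/4}(Q-2)\,\PP(T_{Q-1})\le|\mathcal N|\le e^{L/4}.
\]
Thus $\PP(T_{Q-1})\le Ce^{-L/2}\le C/p$. The loss is at most $4r^2=256p$, so $T_{Q-1}$ contributes at most $C$ to the risk.

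Outside $T_{Q-1}$, we have $\dist(\theta,F)\le2\delta+r_0\le3\delta$. A ball of radius $\delta/2$ contains at most one point of $F$. By Lemma \ref{entropy}(a), for $t\ge1$ the ball $B(\theta,3t\delta)$ therefore contains at most
\[
\exp(H\lceil\log_26t\rceil)\le\exp(4Ht)\le\exp(t(3\delta)^2)
\]
points of $F$. Since $F$ is independent of $Y_2$, Lemma \ref{select} bounds the remaining risk by $C\delta^2\le C(\epsilon^2+\epsilon^2p/L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
We may assume $\eta<1/4$. Fix $\beta\in(1/2-\eta,1/2)$, and suppose an estimator as in (a) or (b) exists. We construct a test for a clique of size $k+1=\lfloor n^\beta\rfloor$ in a graph on $n=p+1$ vertices.

\emph{Gaussian data from edges.} We use the device of Ma and Wu \cite{MW}; see also \cite{BBH}. Let $\sigma=\lceil10\sqrt{\log p}\rceil$. Let $\nu_1$ be $N(1,\sigma^2)$ conditioned on $(-\infty,\sigma^2\log(3/2)]$. The discarded mass is at most $p^{-4}$. The density of $\nu_1$ with respect to $N(0,\sigma^2)$ is at most $\frac32(1-p^{-4})^{-1}\le2$. Hence $\nu_0=2N(0,\sigma^2)-\nu_1$ is a probability measure. Both measures can be sampled by rejection.

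\emph{The test.} For each vertex $j$, let $A$ be the signed adjacency matrix of the other $p$ vertices. Independently draw $Y_i\sim\nu_1$ if $i$ is adjacent to $j$, and $Y_i\sim\nu_0$ otherwise. Run the estimator on $Y$ with $K=K_{\rm LP}(A)$ in case (a), or $K=K_{\rm SDP}(A)$ in case (b). Let $T$ index the $k$ largest coordinates of its output $\hat\theta$. Declare a clique if $1_T^\top A1_T\ge k^2/2$ for some $j$.

Under $G(n,1/2)$, Hoeffding's inequality and a union bound show that, with probability $1-o(1)$, no set of $k$ vertices meets this threshold.

\emph{The planted case.} Let $j$ belong to the clique, and let $S$ be the rest of the clique. Given $S$, the edges at $j$ are independent of $A$. Thus, given $(A,S)$, the $Y_i$ are independent, with law $\nu_1$ on $S$ and law $(\nu_0+\nu_1)/2=N(0,\sigma^2)$ elsewhere. The law of $Y$ is within $p^{-3}$ of $N(1_S,\sigma^2I)$ in total variation.

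On the event of Lemma \ref{spike}, $1_S\in K$. Projection onto $\RR1_S$ then shows that
\[
R^*(K_{\rm LP}(A))\le\sigma^2+C\sqrt{k\log p},\qquad R^*(K_{\rm SDP}(A))\le\sigma^2+C\log^4p .
\]
By the choice of $\beta$, the assumed risk bound is $o(k)$ in both cases. So $|\hat\theta-1_S|^2\le k/20$ with probability $1-o(1)$.

Pair each $i\in T\setminus S$ with a distinct $i'\in S\setminus T$. Since $\hat\theta_i\ge\hat\theta_{i'}$, each pair contributes $\hat\theta_i^2+(1-\hat\theta_{i'})^2\ge1/2$ to the loss. Hence $|T\cap S|\ge0.9k$, and
\[
1_T^\top A1_T\ge0.81k^2-k-0.19k^2\ge k^2/2
\]
for large $k$. Both error probabilities tend to zero, contradicting the hypothesis.
\end{proof}

\appendix

\section{Proofs of the Technical Lemmas}\label{applem}

\begin{proof}[Proof of Lemma \ref{entropy}]
Part (a) is the rescaled Fano argument used in \cite{CLR,N23}. Let $r\ge r_0$, and take a maximal set $F\subset K\cap B(x,r)$ with pairwise distances greater than $r/2$. Shrink $F$ toward $x$ by the factor $r_0/r$. The new points lie in $K$, and their pairwise distances lie in $(r_0/2,2r_0]$.

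An estimator of risk at most $2\epsilon^2$ identifies each of them with error probability at most $2\epsilon^2/(r_0/4)^2=1/2$. The Kullback--Leibler divergences are at most $2r_0^2$. Fano's inequality gives $\log|F|\le4r_0^2+2\log2\le H$. By maximality, $F$ covers $K\cap B(x,r)$ at radius $r/2$. Iterating around each new center proves (a).

Part (b) is trivial for $r\le r_0$. For $r>r_0$, the iteration builds a tree with at most $e^{jH}$ nodes at depth $j$, each within $2^{1-j}r$ of its parent. Every point of $K\cap B(x,r)$ is within $r_0$ of a leaf. Hence
\[
w(K\cap B(x,r))\le\sum_{j\ge1}2^{1-j}r\sqrt{2jH}+r_0\sqrt p\le C\epsilon(r+\sqrt p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{select}]
Take $f_0\in F$ within $\delta$ of $\theta$, and let $f\in F$ have $d=|f-\theta|\ge5\delta$. If $f$ is selected, then $2\ip{Y'-\theta}{f-f_0}\ge d^2-\delta^2$. Since $|f-f_0|\le d+\delta$, this has probability at most $e^{-(d-\delta)^2/16}\le e^{-d^2/25}$. For each integer $s\ge60$,
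\[
\PP\big(s\delta\le|\hat f-\theta|<(s+1)\delta\big)\le\exp\big((s+1)\delta^2-s^2\delta^2/25\big)\le e^{-s}.
\]
Summing over $s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stable}]
Apply Lemma \ref{entropy} with $\epsilon^2=\max\{R^*(K),1\}$, and put $\delta^2=16r_0^2+6H+\log(2p)$. Choose at most $2p$ points $v_j$ that cover the segment $[-v,v]$ at radius $1$.

Let $\theta\in K_v$ and $s\ge1$. Since $K_v\subset K+[-v,v]$, each point of $K_v\cap B(\theta,s\delta)$ is within $1$ of one of the sets
\[
v_j+\big(K\cap B(\theta-v_j,s\delta+1)\big).
\]
Each non-empty intersection lies in a ball of radius $4s\delta$ centered in $K$. Cover it at radius $\delta/4$. This covers $K_v\cap B(\theta,s\delta)$ by at most $2p\exp(H\lceil\log_216s\rceil)\le\exp(s\delta^2)$ balls of radius $\delta/2$. Now apply Lemma \ref{select} to a maximal subset of $K_v$ with pairwise distances greater than $\delta$.
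\end{proof}

\begin{proof}[Proof of Lemma \ref{spike}]
Write $A=1_S1_S^\top-I_S+E$, where $I_S$ is the coordinate projection onto $S$. The symmetric matrix $E$ vanishes on the diagonal and on $S\times S$. Its other entries above the diagonal are independent signs.

For $J\subset\{1,\dots,p\}$, the principal submatrix $E_J$ satisfies $\PP(\|E_J\|>C(\sqrt{|J|}+t))\le4e^{-t^2}$ \cite[Section 4.4]{Ve}. Take $t^2=3|J|\log p$ and a union bound. Together with Hoeffding's inequality, this shows that with probability $1-o(1)$,
\begin{equation}\label{good}
\|E_J\|\le C\sqrt{|J|\log p}\ \text{ for all }J,\qquad\|E1_S\|_\infty\le b-1 .
\end{equation}
Assume \eqref{good}. Since $A1_S-k1_S=E1_S-1_S$, we have $1_S\in K_{\rm SDP}(A)$, with $X=1_S1_S^\top$.

\emph{The polytope.} Let $x\in K_{\rm LP}(A)$. The duality of $\ell_1$ and $\ell_\infty$ gives $k|x|^2-x^\top Ax\le bk$. The vector $x$ is a convex combination of indicators of sets of size at most $k$. By bilinearity and \eqref{good}, $x^\top Ex\le Ck\sqrt{k\log p}$. Also $x^\top Ax\le\ip{1_S}x^2+x^\top Ex$. Therefore
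\[
\dist(x,\RR1_S)^2=|x|^2-\ip{1_S}x^2/k\le b+C\sqrt{k\log p}.
\]

\emph{The semidefinite set.} Let $x\in K_{\rm SDP}(A)$ with witness $X$, and put $z=x-I_Sx$. Let $J$ be disjoint from $S$. Since $X\succeq xx^\top$ and $X$ vanishes on non-edges,
\[
\ip{1_J}x^2\le1_J^\top X1_J=\Tr\,X_J+\Tr\,E_JX_J\le(1+\|E_J\|)\ip{1_J}x .
\]
Thus $\ip{1_J}x\le C\sqrt{|J|\log p}$. Together with $\sum_iz_i\le k$, this shows that the $j$th largest coordinate of $z$ is at most $\min\{C\sqrt{(\log p)/j},\,k/j\}$. In particular $|z|\le C\log p$.

Let $z^{(l)}$ keep the coordinates of $z$ with ranks in $[2^l,2^{l+1})$. Then $|z^{(l)}|\le\min\{C\sqrt{\log p},\,k2^{-l/2}\}$. By \eqref{good},
\[
|I_SEz^{(l)}|\le C\sqrt{(k+2^l)\log p}\;|z^{(l)}|\le Ck\log p .
\]
Summing over $l$ gives $|I_SEz|\le Ck\log^2p$. Finally,
\[
I_S(Ax-kx)=\ip{1_S}x1_S-(k+1)I_Sx+I_SEz,
\]
and the left side has Euclidean norm at most $b\sqrt k$. Hence
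\[
\dist(x,\RR1_S)\le|z|+\frac{b\sqrt k+Ck\log^2p}{k+1}\le C\log^2p .\qedhere
\]
\end{proof}

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{ratio}]
If $R^*(K)\ge1$, apply \eqref{lse} with $\epsilon^2=R^*(K)$. Otherwise let $d$ be the diameter of $K$. By \eqref{lse} with $\epsilon=1$, least squares has risk at most $\min\{C\sqrt p,d^2\}$. A two-point bound gives $R^*(K)\ge c\min\{1,d^2\}$. This proves the first claim. The second follows from Theorem \ref{trade}, because $\mathcal E(p,\sqrt2,Q)\le2\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symm}]
Problem \eqref{rho} is invariant under conjugation by the orthogonal symmetries of $K$. By concavity, averaging an optimizer over this group gives an optimizer of the form $sI$. The constraints then read $s\le r^2$ and $s\ell\le1$, and the objective is $ps/(1+s)$.
\end{proof}

\end{document}
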